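\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\K{{\mathbb K}}
\def\k{{\mathbf k}}
\def\g{{\mathfrak g}}
\def\vv{{\mathfrak v}}
\def\X{{\mathfrak X}}
\def\GG{{\mathcal G}}
\def\om{\omega}
\def\eps{\epsilon}
\def\La{\Lambda}
\renewcommand{\hom}{\operatorname{Hom}}
\newcommand{\h}{\operatorname{H}}
\newcommand{\Def}{\operatorname{Def}}

\begin{document}

\title{On deformation spaces of convex projective 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Murphy's Law holds for moduli spaces of convex projective structures on closed hyperbolic 3-manifolds. Up to a smooth factor, every singularity defined over $\Q$ occurs in such a moduli space, and every singularity cut out by odd polynomials over $\Q$ occurs at the hyperbolic structure itself. For orientable manifolds, where Poincar\'e duality rules this out, we prove universality for irreducible components.
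\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that moduli spaces of geometric structures on closed hyperbolic 3-manifolds can be arbitrarily singular. Throughout, $G=PGL(4)$. If $M$ is a closed hyperbolic 3-manifold with fundamental group $\pi$, the Klein model turns its holonomy into a representation $\rho_0:\pi\to PO(3,1)<G(\R)$, and hence into a point $[\rho_0]$ of the character scheme
$$
\X(\pi,G)=\hom(\pi,G)/\!/G.
$$
The real points near $[\rho_0]$ parameterize {\em convex projective structures} on $M$, that is, realizations of $M$ as the quotient of a properly convex domain in $\R P^3$ \cite{Ko}. All real representations in the connected component of $\rho_0$ are discrete and faithful \cite{B}; see \cite{CLM} for a survey. For a surface the analogous moduli space is smooth, and indeed a cell \cite{G2}, as is every Hitchin component \cite{Hi}.

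Universality theorems for moduli spaces go back to Mn\"ev \cite{Mn}; see also \cite{KM2,Va}. Kapovich and Millson \cite{KM3} proved one for representations of closed 3-manifold groups to $PO(3)$ and $SL(2)$. Their manifolds contain two-sided projective planes and their representations are neither faithful nor discrete. They asked whether hyperbolic manifolds could be used instead. With $SL(2)$ as the target, Weil rigidity excludes the most interesting representation, the holonomy. We prove that with $PGL(4)$ as the target, universality holds at the holonomy.

In the statements below, germs are taken with their nilpotents, and a polynomial $f$ is {\em odd} if $f(-\xi)=-f(\xi)$.

\begin{thm}\label{main}
Let $X\subset\C^N$ be an affine scheme defined by odd polynomials with rational coefficients. Then there exist:

1. A closed hyperbolic 3-manifold $M$, with fundamental group $\pi$ and holonomy $\rho_0$.

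2. An isomorphism of real-analytic germs
$$
(\X(\pi,G),[\rho_0])\cong (X\times\R^k,0),
$$
for some $k$.
\end{thm}

\begin{rem}
Oddness cannot be dropped. Projective duality fixes $\rho_0$. By Weil rigidity and Poincar\'e duality, it acts as $-1$ on $\h^1(\pi,sl(4))$ and on $\h^2(\pi,sl(4))$. Hence, for every closed hyperbolic 3-manifold, the germ at $[\rho_0]$ is the zero scheme of an odd Kuranishi map.
\end{rem}

At nearby structures the parity restriction disappears.

\begin{cor}\label{cor:murphy}
Let $X$ be any affine scheme of finite type over $\Q$. There exist a closed hyperbolic 3-manifold $M$ and an integer $k$ with the following property. For every $x\in X(\R)$ there are convex projective structures on $M$, arbitrarily close to the hyperbolic one, whose holonomy $\rho$ satisfies
$$
(\X(\pi_1(M),G),[\rho])\cong(X\times\R^k,(x,0)).
$$
\end{cor}

Passing to another real form of $G$, we obtain Murphy's Law for complex-hyperbolic Kleinian groups.

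\begin{cor}\label{cor:complex}
Corollary \ref{cor:murphy} also holds with $PU(3,1)$ in place of $G(\R)$ and faithful convex-cocompact representations in place of holonomies of convex projective structures.
\end{cor}

\begin{example}
For every odd $\ell\ge3$ there is a closed hyperbolic 3-manifold for which the analytic local ring of $\X(\pi,G)$ at $[\rho_0]$ is
$$
\R\{t,t_1,\ldots,t_k\}/(t^\ell).
$$
Its hyperbolic structure has an infinitesimal projective deformation which extends to order $\ell-1$ and is obstructed at order $\ell$.
\end{example}

Like the manifolds of \cite{KM3}, those of Theorem \ref{main} are nonorientable. This is unavoidable, as we explain in \S\ref{sec:orientable}. For orientable manifolds we prove:

\begin{thm}\label{orientable}
Let $X$ be a reduced irreducible affine variety over $\Q$. There exist a closed orientable hyperbolic 3-manifold $M$ and an integer $k$ with the following property. For every $x\in X(\R)$ there are convex projective structures on $M$, arbitrarily close to the hyperbolic one, at which the complex-analytic germ of $\X(\pi_1(M),G)$ has a union of irreducible components isomorphic to $(X\times\C^k,(x,0))$.
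\end{thm}

The proofs have two parts. First we construct three types of hyperbolic orbifolds, each bounded by four totally geodesic spheres with three cone points. Each boundary sphere carries a real projective invariant. The first type of orbifold adds these invariants, the second imposes a nonlinear relation on them, and the third copies them. By gluing such orbifolds we encode any system of odd equations.

Then we remove the torsion. An arbitrary manifold covering will not do, since it may have new deformations. We show that when the cone orders are suitable powers of a large prime, a generic cyclic covering has none.

\begin{rem}
The first type of orbifold and its linear relation come from the work of Marquis \cite{Ma} on truncation polyhedra, which rests on Vinberg's theory \cite{Vi}. The link complements obtained from this type alone were studied by Costantino and Thurston \cite{CT}. The gluing parameters are the bending parameters of Johnson and Millson \cite{JM}. Our nonlinear relation comes from a point reflection; point reflections are also central, in a different way, to \cite{PP} and \cite{KM3}. Relations among roots of unity were used to control the homology of abelian coverings in \cite{SA}.
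\end{rem}

\section{Preliminaries}

\subsection{Deformation spaces}

We write $\Z_m=\Z/m\Z$. Fundamental groups and cohomology of orbifolds are understood in the orbifold sense. A real-analytic germ is a complex-analytic germ with a real structure; we will sometimes use the complex points of a small representative. As a module over $O(3,1)$, the Lie algebra of $G(\R)$ splits as
$$
\g=sl(4,\R)=so(3,1)\oplus\vv,
$$
where $\vv$ consists of the traceless operators which are self-adjoint for the Lorentzian form.

Let $B$ be a compact connected hyperbolic 3-orbifold with totally geodesic, possibly empty, boundary. The Zariski closure of its holonomy $\rho_0$ contains the identity component of $PO(3,1)$. Thus $\rho_0$ is stable and has trivial centralizer, and near $\rho_0$ the representation scheme is a principal $G$-bundle over the character scheme; see \cite{JM}. We put
$$
\Def(B)=(\X(\pi_1(B),G),[\rho_0]).
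$$
This germ carries a universal family of flat $G$-bundles on $B$. Its Zariski tangent space is $\h^1(B,\g)$.

\begin{lem}\label{lem:finite}
1. If a finite group acts on a germ and acts trivially on its Zariski tangent space, then it acts trivially on the germ.

2. If $B\to B/K$ is a finite regular covering, then $\Def(B/K)$ is the fixed subgerm $\Def(B)^K$.
\end{lem}
\begin{proof}
For Part 1, averaging a set of generators of the maximal ideal gives invariant generators. For Part 2, suppose that a deformation of the flat bundle on $B$ is isomorphic to its translates under $K$. Since it has no automorphisms, these isomorphisms are unique. They therefore define an action of $K$, and the deformation descends uniquely to $B/K$.
\end{proof}

\subsection{Coxeter groups}\label{sec:Coxeter}

We say that an edge of a hyperbolic polyhedron has {\em label} $m$ if its dihedral angle is $\pi/m$. Consider the Coxeter group generated by the reflections in a set of faces of a Coxeter polyhedron, and assume that the normals to these faces span $\R^4$. We recall from \cite{Vi} how to describe its deformations.

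Write the reflections as $r_i=1-v_i\otimes\alpha_i$ and form the {\em Cartan matrix} $a_{ij}=\alpha_i(v_j)$, so that $a_{ii}=2$. At the hyperbolic point we take it to be twice the Gram matrix. An edge $ij$ with label $2$ imposes $a_{ij}=a_{ji}=0$. An edge with label $m\ge3$ imposes $a_{ij}a_{ji}=4\cos^2(\pi/m)$, that is,
\begin{equation}\label{eq:omega}
a_{ij}=-2\cos(\pi/m)\,e^{\om_{ij}},\qquad \om_{ji}=-\om_{ij}.
\end{equation}
The deformation space is the germ of the space of rank $4$ matrices satisfying these conditions, modulo conjugation by positive diagonal matrices. This description holds scheme-theoretically. Indeed, representations of the finite dihedral groups are infinitesimally rigid, and a matrix of rank $4$ factors through a free module of rank $4$, uniquely up to $GL(4)$.

\subsection{Turnovers}

A {\em turnover} $P$ is a hyperbolic sphere with three cone points; all cone orders will be at least $4$. It is the double of a triangle. We let $r$ denote the reflection exchanging the two triangles. Every isometry between turnovers commutes with $r$.

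Let $\Def(P)$ be the germ of $\X(\pi_1(P),SL(3))$ at the Fuchsian representation. It is smooth. An orientation of $P$ gives it the cup product symplectic form $\Omega_P$ \cite{G1}, and $r^*\Omega_P=-\Omega_P$. We regard $SL(3)$ as a subgroup of $G$, with centralizer $Z=\{\operatorname{diag}(1,1,1,s)\}$.

\begin{lem}\label{lem:turnover}
The germ $\Def(P)$ has dimension $2$. Conjugating its universal family gives an isomorphism from the germ of $G/Z\times\Def(P)$ to the germ of $\hom(\pi_1(P),G)$.
\end{lem}
\begin{proof}
Let $\mu_1,\mu_2,\mu_3$ be the loops around the cone points. For a self-dual module $U$,
$$
\dim\h^1(P,U)=\dim U-\sum_i\dim U^{\mu_i}+2\dim\h^0(P,U).
$$
This equals $2,0,0$ for $U=sl(3,\R),\ \R^{2,1},\ \R$ respectively. Since $\g=sl(3,\R)\oplus\R^{2,1}\oplus\R^{2,1}\oplus\R$, the map in the lemma is bijective on Zariski tangent spaces. Its source is smooth, so it is an isomorphism.
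\end{proof}

We call the fixed curve $\Def(P)^r$ the {\em axis} of $P$. As in Lemma \ref{lem:finite}, it is the deformation space of the triangle reflection group. A cyclic order on the sides of the triangle therefore gives a coordinate
$$
x=\om_{12}+\om_{23}+\om_{31}
$$
on the axis, which we call the {\em current} of $P$. Reversing the cyclic order changes its sign.

\begin{lem}\label{lem:weil}
If $\partial B$ consists of turnovers, then $\h^1(B,\g)=\h^1(B,\vv)$.
\end{lem}
\begin{proof}
First cohomology with coefficients in $so(3,1)$ vanishes for the double of $B$, by Weil rigidity \cite{W}. It vanishes for $\partial B$ by the formula above. By the Mayer--Vietoris sequence it vanishes for $B$.
\end{proof}

\section{Representations of the building blocks}

Fix distinct integers $n,n'\ge4$ and put
$$
c=2\cos(\pi/n),\qquad c'=2\cos(\pi/n').
$$

\subsection{Three types of blocks}

We will use polyhedra with truncated vertices. The edges of each truncation triangle have label $2$. We make such a polyhedron into an orbifold by declaring the original faces to be mirrors and the truncation triangles to be the boundary.

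\smallskip
{\bf Type T.} Take a tetrahedron with all four vertices truncated. Its edges have label $n$, except that one of them may have label $n'$. The block is the orientation double covering.

\smallskip
{\bf Type S.} Take a cube with faces $1,2,3,1',2',3'$, where $i'$ is opposite to $i$, and truncate all eight vertices. The edges $12$ and $1'2'$ have label $n'$ and the others have label $n$. Divide by the central symmetry $\iota$. The block is the orientation double covering of the quotient.

\smallskip
{\bf Type C.} Take a cube with faces $a_1,a_2,a_3$ around one vertex and opposite faces $b_1,b_2,b_3$ around the opposite vertex. Truncate these two vertices. The edges $a_ia_j$ and $b_ib_j$ have label $n$, and the edges $a_ib_j$, $i\ne j$, have label $2$. The block is the covering with deck group $\langle\sigma_a,\sigma_b\rangle\cong\Z_2^2$, where the reflections in the $a_i$ map to $\sigma_a$ and those in the $b_i$ map to $\sigma_b$.

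\smallskip
In these polyhedra the only prismatic 3-circuits surround truncation triangles and have angle sum less than $\pi$. No prismatic 4-circuit is right-angled, and each vertex lies on two right-angled edges. So they exist and are unique, by Andreev's theorem \cite{RHD}. Uniqueness shows that their combinatorial symmetries are isometries; in particular, $\iota$ is the reflection in an interior point.

Each block $B$ is orientable and is bounded by four totally geodesic turnovers, its {\em ports}. Its singular locus consists of six disjoint arcs. In types T and S there is one arc for each pair of ports, and the deck involution, again denoted $r$, acts on every port as $r$. In type C there are two {\em $a$-ports}, joined by three arcs, and two {\em $b$-ports}, joined by three arcs. The involution $\sigma_a$ acts as $r$ on each $a$-port and exchanges the $b$-ports, and symmetrically for $\sigma_b$.

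An arc of order $n'$, its meridian, and the two ports it meets are called {\em special}. All other arcs, meridians and ports are {\em ordinary}. A superscript $\circ$ denotes the complement of the singular locus.

\begin{lem}\label{lem:groups}
1. Let $B$ have type T, and let $P,P'$ be two ports. The groups $\pi_1(P^\circ)$ and $\pi_1(P'^\circ)$, based so as to share the meridian of the arc joining $P$ to $P'$, generate $\pi_1(B^\circ)$.

2. In type S, the corresponding two groups generate $\pi_1(B^\circ)$ together with one more element $g$, and $g^2$ lies in the subgroup which they generate. The eigenvalues of $g$ on $\g$ are $1$, $e^{\pm2\ell}$ and $-e^{\pm\ell}$, for some $\ell>0$.

3. In types T and S, $\h_1(B^\circ,\Q)\cong\Q^3$. The three meridians of a port span a plane which contains none of the other three meridians.

4. In type C, the exterior of the singular locus is the product of a closed surface of genus $2$ with an interval. Given an $a$-port $P$ and a $b$-port $P'$, the group $\pi_1(B^\circ)$ has generators $h_1,\ldots,h_6$ with
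$$
h_1,h_3,h_5\in\pi_1(P^\circ),\qquad h_2,h_4,h_6\in\pi_1(P'^\circ),\qquad h_1h_2\cdots h_6=1.
$$
Moreover $\h_1(B^\circ)=\h_1(P^\circ)\oplus\h_1(P'^\circ)$. The involution $\sigma_b$ acts trivially on the first summand and $\sigma_a$ acts trivially on the second.
\end{lem}
\begin{proof}
In type T, the group $\pi_1(B^\circ)$ is the even subgroup of the free product of the groups $\langle r_i\rangle\cong\Z_2$. It is free on $r_1r_2,r_1r_3,r_1r_4$, and the meridians are the $r_ir_j$. This gives Part 1, and Part 3 for this type.

In type S, it is the even subgroup of $\langle r_1\rangle*\langle r_2\rangle*\langle r_3\rangle*\langle\iota\rangle$, which is free on $g_i=\iota r_i$. After renaming the faces, we may assume that the two ports come from the vertices $123$ and $123'$. Their groups are
$$
\langle g_1^{-1}g_2,\ g_1^{-1}g_3\rangle,\qquad\langle g_1^{-1}g_2,\ g_1^{-1}g_3^{-1}\rangle.
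$$
So we can take $g=g_3$. Its holonomy is a translation composed with a half-turn about the same axis, and has eigenvalues $e^{\pm\ell},-1,-1$ on $\R^4$. The homology classes of the meridians are $\pm g_i\pm g_j$, and those of the first port are the $g_i-g_j$. This proves Parts 2 and 3.

In type C, removing neighborhoods of the six edges labelled $n$ leaves a hexagonal prism with mirrored sides and right-angled vertical edges. Its $\Z_2^2$-covering is the asserted product. The deck group is transitive on the pairs $(P,P')$, so it suffices to treat one pair. Let $s_1,\ldots,s_6$ be the reflections in $a_1,b_2,a_3,b_1,a_2,b_3$, with indices modulo $6$. Consecutive ones commute. Put $h_k=s_ks_{k+2}$. Then
$$
h_1\cdots h_6=s_1(s_2s_3)(s_3s_4)(s_4s_5)(s_5s_6)(s_6s_1)s_2=1.
$$
The element $h_k$ is inverted by $s_k$ and commutes with $s_{k+1}$. Every $s_j$ differs from $s_k$ or from $s_{k+1}$ by an element of $\langle h_1,\ldots,h_6\rangle$. This subgroup is therefore normal, with quotient $\Z_2^2$, and so equals $\pi_1(B^\circ)$. The map $\h_1(P^\circ)\oplus\h_1(P'^\circ)\to\h_1(B^\circ)\cong\Z^4$ is then onto, hence bijective. The last assertion holds because $s_{k+1}$ commutes with $h_k$.
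\end{proof}

\begin{lem}\label{lem:anti}
Let $\sigma$ be one of the deck involutions $r,\sigma_a,\sigma_b$ of a block $B$, and let $P,P'$ be two ports preserved by $\sigma$. If $\xi\in\h^1(B,\g)$ vanishes on $P$ and $P'$, and $\sigma^*\xi=-\xi$, then $\xi=0$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:weil} we may take coefficients in $\vv$. Let $\Sigma$ be the surface formed by $P^\circ$, $P'^\circ$ and the annuli around the arcs joining $P$ to $P'$. The restriction $\h^1(B,\vv)\to\h^1(\Sigma,\vv)$ is injective. In types T and C this is because $\pi_1(\Sigma)$ maps onto $\pi_1(B)$. In type S we use in addition that a cocycle satisfies $\xi(g^2)=(1+g)\xi(g)$ and that $1+g$ is invertible.

The restriction of $\xi$ to $\Sigma$ comes from
$$
\h^1(\Sigma,P^\circ\sqcup P'^\circ;\vv)=\bigoplus_\mu\vv^\mu,
$$
where $\mu$ runs over the cores of the annuli. The involution $\sigma$ preserves each annulus and each of its boundary circles. So it acts on $\vv^\mu$ as conjugation by a reflection whose mirror contains the axis of the rotation $\mu$. Let $U\subset\R^{3,1}$ be the fixed plane of $\mu$. A self-adjoint operator commuting with $\mu$ preserves $U$, and is a scalar on $U^\perp$ since $\mu$ has order at least $3$. It therefore commutes with the reflection. Hence $\sigma^*\xi=\xi$, and $\xi=0$.
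\end{proof}

\subsection{The block equations}

By Lemma \ref{lem:turnover}, each port $P$ gives a morphism $\Def(B)\to\Def(P)$. Let
$$
\Def^\flat(B)\subset\Def(B)
$$
be the scheme-theoretic intersection of the preimages of the four axes. The currents $x_1,\ldots,x_4$ of the ports are functions on $\Def^\flat(B)$.

\begin{prop}\label{prop:blocks}
The cyclic orders of the ports can be chosen, invariantly under the deck group, so that the following holds.

1. In type T, the currents identify $\Def^\flat(B)$ with the germ at $0$ of
$$
x_1+x_2+x_3+x_4=0.
$$

2. In type S, with ports $1$ and $2$ special, they identify $\Def^\flat(B)$ with the germ at $0$ of
$$
c'\sinh\frac{x_1+x_2}2+c\sinh\frac{x_3+x_4}2=0.
$$

3. In type C, the germ $\Def^\flat(B)$ is smooth of dimension $3$, and the currents define a submersion onto the line
$$
x_1=x_2=x_3=x_4.
$$
\end{prop}

We call these the {\em block equations}. There is one for each block of type T or S, and there are three for each block of type C.

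\begin{proof}
Let $K$ be the deck group. The germ $\Def^\flat(B)$ is $K$-invariant and contains $\Def(B)^K$. If $\xi$ is tangent to $\Def^\flat(B)$ and $\sigma$ is as in Lemma \ref{lem:anti}, then that lemma applies to $\xi-\sigma^*\xi$. So $K$ acts trivially on the tangent space of $\Def^\flat(B)$. By Lemma \ref{lem:finite},
$$
\Def^\flat(B)=\Def(B)^K=\Def(B/K).
$$
We compute the last germ as in \S\ref{sec:Coxeter}.

\smallskip
1. The Cartan matrix has size $4$, so the rank condition is open. The numbers $\om_{ij}$ form an arbitrary 1-cochain on the simplex with vertices $1,2,3,4$. Diagonal conjugation changes it by a coboundary. The currents are the values of $d\om$ on the four faces, oriented as the boundary of the simplex. The claim follows.

\smallskip
2. The involution $\iota$ remains conjugate to $\operatorname{diag}(-1,-1,-1,1)$ under deformation. Taking $v_{i'}=\iota v_i$ and $\alpha_{i'}=\alpha_i\iota$, we find that the deformations are given by Cartan matrices
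$$
\begin{pmatrix}A&A'\\A'&A\end{pmatrix},\qquad \operatorname{rank}(A+A')=1,\quad\operatorname{rank}(A-A')=3,
$$
modulo simultaneous diagonal conjugation of $A$ and $A'$. The second rank condition is open. The off-diagonal entries of $A$ and $A'$ are given by \eqref{eq:omega}, with parameters $\om_{ij}$ and $\om'_{ij}$. Only the first rank condition constrains the diagonal of $A'$.

A $3\times3$ array of invertible off-diagonal entries $m_{ij}$ can be completed to a matrix of rank one exactly when $m_{12}m_{23}m_{31}=m_{21}m_{32}m_{13}$. The completion is unique: $m_{ii}=m_{ij}m_{ki}/m_{kj}$. We apply this to $A+A'$. Put $2s=\om_{23}+\om'_{23}+\om_{31}+\om'_{31}$. Then $m_{23}m_{31}/m_{32}m_{13}=e^{2s}$, and the condition becomes
$$
e^{2s}(c'e^{\om_{12}}+ce^{\om'_{12}})=c'e^{-\om_{12}}+ce^{-\om'_{12}}.
$$
Equivalently, $c'\sinh(\om_{12}+s)+c\sinh(\om'_{12}+s)=0$. The currents at the vertices $123$, $123'$, $1'23$ and $12'3$ are
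\begin{align*}
x_1&=\om_{12}+\om_{23}+\om_{31},& x_2&=\om_{12}+\om'_{23}+\om'_{31},\\
x_3&=\om'_{12}+\om_{23}+\om'_{31},& x_4&=\om'_{12}+\om'_{23}+\om_{31}.
\end{align*}
They determine $\om-\om'$ and $d\om$, so they are linear coordinates on the 4-dimensional space of pairs $(\om,\om')$ modulo conjugation. Finally, $x_1+x_2=2(\om_{12}+s)$ and $x_3+x_4=2(\om'_{12}+s)$.

\smallskip
3. Let $A(x)$ be the $3\times3$ circulant matrix with entries $a_{ii}=2$, $a_{i,i+1}=-ce^{x/3}$ and $a_{i+1,i}=-ce^{-x/3}$. Diagonal conjugation brings the Cartan matrix to the form
$$
\begin{pmatrix}A(x)&D\\D'&A(x')^{t}\end{pmatrix},
$$
with $D,D'$ diagonal. For suitable cyclic orders, $x$ is the current of both $a$-ports and $x'$ is the current of both $b$-ports. Let $W$ be the germ of those $(x,x',D,D')\in\R^8$ for which the rank is $4$. Then $\Def^\flat(B)$ is the quotient of $W$ by the free action $(D,D')\mapsto(\lambda D,\lambda^{-1}D')$.

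At the hyperbolic point $x=x'=0$, and by symmetry $D=D'$ is a negative scalar $d$. The matrix $A(0)$ has the eigenvalue $2+c$ on the plane $U$ of vectors with coordinate sum zero, and its remaining eigenvalue is $2-2c$. Rank $4$ thus forces $d=-(2+c)$, and the kernel is $\{(u,u):u\in U\}$.

Near this point the rank condition consists of four equations. Their linearizations say that the bilinear form
$$
(\dot x-\dot x')\,\frac{dA}{dx}(0)+\dot D+\dot D'
$$
vanishes on $U$. The matrix $\frac{dA}{dx}(0)$ restricts to a nonzero skew form on $U$. Diagonal matrices restrict isomorphically onto the symmetric forms on $U$. Hence the four equations are independent, $W$ is smooth of dimension $4$, and $x$ is a submersion on $W$.

It remains to show that $x=x'$ holds identically on $W$, and not only to first order. When $x=x'$, exchanging the two block columns gives the {\em symmetric} matrix
$$
\begin{pmatrix}D&A(x)\\A(x)^{t}&D'\end{pmatrix}.
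$$
For symmetric matrices of size $6$, the rank $4$ condition is locally given by three equations. So $W\cap\{x=x'\}$ has complex dimension at least $7-3=4$. Since $W$ is smooth of dimension $4$, this subgerm is all of $W$.
\end{proof}

Now orient $B$, and orient its ports $P_i$ as its boundary. Let $q$ be a complex point of $\Def^\flat(B)$ near the base point. For $\xi\in T_q\Def(B)$ put
$$
y_i(\xi)=\Omega_{P_i}\big(\xi|_{P_i},\,\partial/\partial x_i\big).
$$

\begin{lem}\label{lem:stokes}
1. The covector $\sum_i y_i(\xi)\,dx_i$ is a linear combination of the differentials of the block equations of $B$. The vector $\xi$ is tangent to $\Def^\flat(B)$ if and only if all $y_i(\xi)$ vanish.

2. Let $B$ have type T. If $\xi\in\h^1(B,\g)$ vanishes on one port and $r^*\xi=-\xi$, then $\xi=0$.
\end{lem}
\begin{proof}
By Stokes' theorem, $\sum_i\Omega_{P_i}(\xi|_{P_i},\eta|_{P_i})=0$ for all $\eta\in T_q\Def(B)$. Taking $\eta$ tangent to $\Def^\flat(B)$ gives the first assertion. Since $\Def(P_i)$ is a symplectic surface, $y_i(\xi)=0$ means that $\xi|_{P_i}$ is tangent to the axis. This gives the second.

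In Part 2, all $y_i(\xi)$ are equal by Part 1, so all of them vanish. The restriction of $\xi$ to each port is then both invariant and anti-invariant under $r$, hence zero. Now apply Lemma \ref{lem:anti}.
\end{proof}

\section{A universality theorem for the block equations}

An {\em elementary system} is a finite system of equations in unknowns $u_1,u_2,\ldots$, each having one of the forms
\begin{gather}
u_i+u_j+u_k+u_l=0,\tag{T}\\
c'\sinh\frac{u_i+u_j}2=c\sinh\frac{u_k+u_l}2.\tag{S}
\end{gather}
Indices may be repeated. We consider only solutions near the origin, and we use the coordinates $\xi_i=\tanh u_i$.

Call a germ of a function $F(\xi_1,\ldots,\xi_N)$, possibly depending on $c$ and $c'$, {\em computable} if there is an elementary system in $u_1,\ldots,u_N$ and some auxiliary unknowns such that, for all distinct $c,c'>0$:

1. The Jacobian matrix of the system with respect to the auxiliary unknowns is square and invertible at the origin.

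2. When the system is solved for the auxiliary unknowns, one of them satisfies $\tanh u=F(\xi_1,\ldots,\xi_N)$.

Computable functions are closed under composition. They are also closed under passing to implicit and inverse functions, provided that the relevant Jacobian is invertible for all distinct $c,c'>0$.

\begin{prop}\label{prop:compute}
Every odd polynomial with rational coefficients is computable.
\end{prop}
\begin{proof}
The equation $o+o+o+o=0$ defines an unknown $o$ equal to zero. Using $o$ and equations (T), we can form negatives and sums of the $u_i$. Write
$$
m_{\alpha,\beta}(\xi)=\frac{\xi+\alpha}{1+\beta\xi}.
$$
By the addition formula for $\tanh$, the functions $-\xi$ and $m_{a,a}(\xi)$ are computable; here $a$ is one of the variables.

Next, (S) allows us to impose $c'\sinh(u+v)=c\sinh(u-v)$. This says that
$$
\tanh v=\kappa\tanh u,\qquad\kappa=\frac{c-c'}{c+c'},\qquad 0<|\kappa|<1.
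$$
So $\kappa\xi$ and $\xi/\kappa$ are computable. Conjugating $m_{b,b}$ by these two scalings shows that $m_{\kappa b,b/\kappa}(\xi)$ and $m_{b/\kappa,\kappa b}(\xi)$ are computable.

Multiplying $2\times2$ matrices gives
$$
m_{a,a}\circ m_{s,t}\circ m_{a,a}=m_{\alpha,\beta},
$$
where
$$
\alpha=\frac{2a+s+a^2t}{1+a^2+a(s+t)},\qquad\beta=\frac{2a+t+a^2s}{1+a^2+a(s+t)}.
$$
Take $(s,t)=(\kappa b,b/\kappa)$. Then $\alpha$ is a computable function of $(a,b)$, being the value of the composition at $0$. So is $\beta$, which is the corresponding value with $s$ and $t$ exchanged. The Jacobian of $(a,b)\mapsto(\alpha,\beta)$ at the origin is $2(\kappa^{-1}-\kappa)\ne0$. Inverting this map, we see that $m_{\alpha,\beta}(\xi)$ is a computable function of the three independent variables $\alpha,\beta,\xi$.

In particular, $\xi+\eta=m_{\eta,0}(\xi)$ is computable. So is $\eta'=m_{0,-\xi}(\eta)=\eta/(1-\xi\eta)$, and therefore so is
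$$
\xi-m_{0,\eta'}(\xi)=\xi^2\eta.
$$
Sums and inverse functions give multiplication by rational numbers. Finally,
$$
4\xi\eta\zeta=(\xi+\eta)^2\zeta-(\xi-\eta)^2\zeta,
$$
and triple products generate all monomials of odd degree.
\end{proof}

Let $X\subset\C^N$ be defined by odd polynomials $f_1,\ldots,f_m$ over $\Q$. Combine elementary systems computing the $f_j$, and add the equation $4u=0$ for each of their $m$ outputs $u$. Then, for every unknown $u$, add a new unknown $\bar u$ and the equation $u+\bar u+o+o=0$, always with the same $o$. This last step makes the incidence graph of unknowns and equations connected. We obtain:

\begin{cor}\label{cor:system}
There is a connected elementary system such that, for all distinct $c,c'>0$, the functions $\tanh u_1,\ldots,\tanh u_N$ identify its germ of solutions with $(X,0)$. Its equations have independent differentials at each complex solution near $0$ where $df_1,\ldots,df_m$ are independent.
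\end{cor}

\section{A universality theorem for hyperbolic orbifolds}

\subsection{Networks}

A {\em network} is a closed hyperbolic orbifold $O$ obtained from finitely many blocks by gluing their ports in pairs. The gluing maps are isometries respecting the cyclic orders of Proposition \ref{prop:blocks}. The glued ports are the {\em joints} of $O$. The singular locus of a network is a link. The {\em graph} of $O$ has a vertex for each block and an edge for each joint.

Let $Y(O)\subset\prod_B\Def(B)$ be the closed subgerm on which, for every joint $P$, the two morphisms to $\Def(P)$ agree. Put
$$
Y^\flat(O)=Y(O)\cap\prod_B\Def^\flat(B).
$$
By Proposition \ref{prop:blocks}, $Y^\flat(O)$ is the product of a smooth germ with the germ of solutions of all the block equations. The unknowns in these equations are the currents of the joints.

\begin{lem}\label{lem:glue}
If $O$ is connected and has $e$ joints, then $\Def(O)\cong Y(O)\times\R^e$.
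\end{lem}
\begin{proof}
A deformation of the flat bundle on $O$, over any base germ, consists of deformations on the blocks and of deformations of the gluing isomorphisms along the joints. The deformations on the blocks have no automorphisms and are classified by morphisms to the germs $\Def(B)$.

For each port $P$ of $B$, use Lemma \ref{lem:turnover} to identify the restriction of the universal family of $B$ with the pull-back of the universal family of $P$. By the same lemma, a gluing isomorphism along a joint $P$ exists if and only if the two morphisms to $\Def(P)$ agree. It is then given by an arbitrary morphism to the one-dimensional germ $(Z,1)$.
\end{proof}

\subsection{The construction}

We start from four small networks.

A {\em T-gate} is the double of a block of type T with all labels equal to $n$. We denote its joints by $P_1,\ldots,P_4$.

To form an {\em S-gate}, glue a block of type S to a block of type T with a special arc, along both special ports. Cyclic orders can be respected, since a special port has an isometry exchanging its two ordinary cone points. Each of the two gluing maps identifies the special meridians of the two blocks up to sign. After composing one map with $r$ if necessary, the signs agree. Then the special circle has an orientable neighborhood, and so the union of the two blocks is orientable. The S-gate is the double of this union. Its ordinary joints are $P_1,P_2$, between the blocks of type T, and $P_3,P_4$, between the blocks of type S.

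For the other two networks, take sixteen copies $T_\eps$, $\eps\in\{\pm1\}^4$, of the block of type T with all labels equal to $n$. Whenever $\eps$ and $\eps'$ differ only in the $i$-th coordinate, glue the $i$-th ports of $T_\eps$ and $T_{\eps'}$ by the identity. Call the result $\tilde J$. For $\delta\in\{\pm1\}^4$, the maps $r:T_\eps\to T_{\delta\eps}$ define an involution of $\tilde J$. We use two values of $\delta$; for both, the involution is free.

The {\em ground} is the quotient for $\delta=(-1,-1,-1,1)$. It is orientable, because $\tilde J$ is oriented by the signs $\eps_1\eps_2\eps_3\eps_4$ and $r$ reverses orientation. Its graph is the Cartesian product $K_4\times K_2$ of complete graphs, which is not bipartite.

The {\em isolator} is the quotient for $\delta=(-1,-1,-1,-1)$. It is nonorientable. Its graph is the complete bipartite graph $K_{4,4}$.

\medskip
We combine networks by two operations. Each begins by cutting along two ordinary joints $P$ and $P'$. To {\em splice} two different networks, glue the two copies of $P$ to the two copies of $P'$, using the same isometry $P\to P'$ twice. To {\em couple} $P$ with $P'$, take a new block of type C. Glue the two copies of $P$ to its $a$-ports by isometries which differ by $\sigma_b$, and the two copies of $P'$ to its $b$-ports by isometries which differ by $\sigma_a$. By choosing which copy goes to which side, we can perform either operation compatibly with given orientations.

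\medskip
Now fix the elementary system of Corollary \ref{cor:system}.

{\bf Step 1.} For each unknown take a ground with one marked joint. For each equation take a gate of the corresponding type.

{\bf Step 2.} If an equation involves $u_i,u_j,u_k,u_l$, in this order, couple the joints $P_1,\ldots,P_4$ of its gate with the marked joints of these unknowns. Couplings at the same marked joint are performed one after another, so that their blocks form a chain.

{\bf Step 3.} Each gate, being a double, has two halves. Splice a new ground into the joint between its second half and the block of type C inserted at $P_1$.

We carry out these steps compatibly with orientations, and obtain a connected orientable network $O_+$.

{\bf Step 4.} Splice an isolator into every ordinary joint of $O_+$. Call the resulting network $O_-$.

All choices in the construction are combinatorial. We make them independently of $n$ and $n'$.

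\begin{thm}\label{thm:orbifold}
Let $X$ be defined by odd polynomials $f_1,\ldots,f_m$ over $\Q$. For all distinct $n,n'\ge4$:

1. $\Def(O_-)\cong(X\times\R^k,0)$ for some $k$. The projection to $X$ is given by hyperbolic tangents of currents.

2. $\Def(O_+)$ contains a closed subgerm isomorphic to $(X\times\R^l,0)$ for some $l$. Small representatives of these two germs coincide near every complex point of the subgerm at which $df_1,\ldots,df_m$ are independent.
\end{thm}
\begin{proof}
We first solve the block equations of $O_+$. Identify each unknown $u$ with the current at one end of its chain. Going along the chain, the three equations of each block of type C set three new currents equal to $u$.

The equation of the first half of a T-gate is then (T). In the first half of an S-gate, the equation of the block of type T determines one of the two special currents, and the other equation becomes (S). The equations of the second half of a gate can be solved for the current of the port adjacent to the ground and, in an S-gate, for one of the special currents.

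The graph of a ground remains connected and non-bipartite when an edge is removed. Its unsigned incidence matrix then still has rank $8$. So the eight equations of each ground can be solved for eight of its interior currents, whatever the currents on its two cut ports are.

Thus the block equations of $O_+$ consist of the elementary system together with equations which can be solved successively for new unknowns; the remaining unknowns are free. It follows that $Y^\flat(O_+)$ is the product of $(X,0)$ with a smooth germ. It also follows that the block equations have independent differentials wherever the $f_j$ do.

\smallskip
1. The graph of an isolator is bipartite and remains connected when an edge is removed. In a spliced isolator, the alternating sum of the eight equations says that the currents on the two cut ports are equal. The remaining seven equations can be solved for interior currents. Hence $Y^\flat(O_-)$ is the product of $Y^\flat(O_+)$ with a smooth germ. By Lemma \ref{lem:glue}, it suffices to prove that
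$$
Y(O_-)=Y^\flat(O_-).
$$

Let $Y_T$ be defined like $Y(O_-)$, but using only the blocks of type T and the joints between two such blocks. Since all gluing maps commute with $r$, applying $r$ to all these blocks at once is an involution of $Y_T$. Let $(\xi_B)$ be an anti-invariant tangent vector to $Y_T$.

Consider a spliced isolator, and lift the classes $\xi_B$ on its blocks to $\tilde J$ cut along two joints. We get anti-invariant classes $\xi_\eps$ on a single model block, with $\xi_{-\eps}=r^*\xi_\eps=-\xi_\eps$. If $T_\eps$ and $T_{\eps'}$ are glued, then $\xi_\eps-\xi_{\eps'}$ vanishes on a port, so $\xi_\eps=\xi_{\eps'}$ by Lemma \ref{lem:stokes}. The graph of the 4-cube remains connected when two edges are removed. Hence all $\xi_\eps$ are equal, and so all are zero. Every other block of type T is adjacent to an isolator, and its class vanishes by the same lemma.

By Lemma \ref{lem:finite}, the involution acts trivially on $Y_T$. So for each port $P$ of a block of type T, the morphism $Y_T\to\Def(P)$ factors through the axis. Every joint of $O_-$ is such a port. This proves Part 1.

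\smallskip
2. Let $q$ be a point of $Y^\flat(O_+)$ at which the block equations have independent differentials, and let $\xi=(\xi_B)\in T_qY(O_+)$. For each block $B$, form the covector of Lemma \ref{lem:stokes}. A joint receives opposite orientations from its two blocks, so the sum of these covectors is zero. By independence, each of them is zero. No block is glued to itself, so all the numbers $y_i(\xi_B)$ vanish, and $\xi$ is tangent to $Y^\flat(O_+)$.

Thus $Y^\flat(O_+)$ is smooth at $q$ and has the same tangent space as $Y(O_+)$. The two spaces therefore coincide near $q$. Lemma \ref{lem:glue} completes the proof.
\end{proof}

\subsection{The complement of the singular locus}

Let $O$ be either $O_+$ or $O_-$. The manifold $E=O^\circ$ does not depend on $n$ and $n'$. Put
$$
L=\h_1(E,\Z)/\text{torsion},
$$
and let $\La\subset L$ be the smallest direct summand containing the special meridians.

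Let $\GG$ be the graph of $O$. Form $\GG_0$ from $\GG$ by splitting each vertex of type C into two bivalent vertices, one for the $a$-ports and one for the $b$-ports. The two graphs have the same edges. Each component of the singular link traces a closed path in $\GG_0$. Recall that an orientation of a graph is {\em Eulerian} if every vertex has equally many incoming and outgoing edges.

\begin{lem}\label{lem:topology}
1. For every joint $P$, the map $\h_1(P^\circ)\to L$ is injective. No ordinary meridian lies in $\La$.

2. For every block $B$ of type C, the map $\h_1(B^\circ)\to L/\La$ is injective.

3. Every cycle of $\GG$ passes through a vertex of type T or S. Any two edges at such a vertex are both incoming for some Eulerian orientation of $\GG_0$.
\end{lem}
\begin{proof}
Undoing all couplings in $O$ gives a network $O'$ whose components are iterated splices of gates, grounds and isolators. We claim that each component has the following property: every rational cohomology class on a punctured joint $P^\circ$ extends to the complement of the singular locus, and if $P$ is ordinary, the extension can be chosen to vanish on all special meridians. By the Mayer--Vietoris sequence, it is enough to find classes on the blocks which agree on the joints.

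For a T-gate the property follows from Lemma \ref{lem:groups}(3) by doubling. In half of an S-gate, a class on either block is the same as a pair of classes on its special ports which agree on the special meridian. By our choice of gluing maps, each class on one block thus extends to the other block, and then to the double. By Lemma \ref{lem:groups}(3) again, a class on an ordinary port extends to its block with value zero on the special meridian.

For a block $T$ of type T we have $\h^1(T^\circ,\Q)=\Q^4/\Q(1,1,1,1)$, where $w$ takes the value $w_i-w_j$ on $r_ir_j$. The involution $r$ acts as $-1$. If the $i$-th port is the one missing the $i$-th face, the restriction of $w$ to it does not depend on $w_i$. So the classes $(\eps_1w_1,\eps_2w_2,\eps_3w_3,0)$ on the blocks $T_\eps$ agree on the joints of $\tilde J$, and they descend to both the ground and the isolator. They realize any prescribed class on any one block. Finally, the property is preserved by splicing. This proves the claim.

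By Lemma \ref{lem:groups}(4), compatible classes on the blocks of $O'$ extend over the blocks of type C, and so give a class on $E$. Dually, $\h_1(P^\circ)$ injects into $L$, and into $L/\La$ if $P$ is ordinary. Every ordinary arc meets an ordinary port, so Part 1 follows. Part 2 follows because each block of type C couples two different components of $O'$, on which classes can be chosen independently.

The edges of $\GG$ joining two vertices of type C form disjoint paths. This gives the first assertion of Part 3. The graphs of our four small networks have no loops and no cut vertices, and splicing preserves this. The graph $\GG_0$ is a subdivision of the graph of $O'$. So, given edges $e,f$ at a 4-valent vertex $v$ of $\GG_0$, there is a simple cycle through $e$ and a third edge at $v$. Orient it so that $e$ is incoming. The remaining edges form a graph with even valences. Decompose it into cycles, and orient these so that $f$ is incoming.
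\end{proof}

\section{Cyclic branched coverings}

We keep the notation of the last subsection. For a prime $p$, let $O_p$ denote the network $O$ with
$$
n=p^3,\qquad n'=p^2.
$$

\begin{thm}\label{thm:cover}
For every sufficiently large prime $p$, there is a regular covering $M_p\to O_p$ with deck group $\Z_{p^3}$ such that $M_p$ is a manifold and $\Def(O_p)\to\Def(M_p)$ is an isomorphism.
\end{thm}

We have to show that no nontrivial character of the deck group occurs in $\h^1(M_p,\g)$. We first prove a vanishing theorem for sufficiently generic characters. Then we show that all nontrivial characters of a suitable deck group become sufficiently generic as $p\to\infty$.

\subsection{A vanishing theorem}

\begin{prop}\label{prop:vanish}
Let $\k\subset\K$ be algebraically closed fields of characteristic zero, and let $V$ be a finite-dimensional representation of $\pi_1(E)$ over $\k$. Let $L=L_0\oplus L_1$, where either $\operatorname{rank}L_0\le1$ or $L_0=\La$. Let $\chi:L\to\K^*$ be a character, and put $V_\chi=V\otimes_\k\K_\chi$. Assume that:

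1. $\chi(L_0)\subset\k^*$, and the values of $\chi$ on a basis of $L_1$ are algebraically independent over $\k$.

2. For each block of type S and each pair of its ports, $1+g$ is invertible on $V_\chi$, where $g$ is as in Lemma \ref{lem:groups}.

Then $\h^1(E,V_\chi)=0$.
\end{prop}
\begin{proof}
Call a meridian {\em resonant} if its class lies in $L_0$. If $\mu$ is not resonant, then $\chi(\mu)$ is transcendental over $\k$, so $\mu$ fixes no nonzero vector of $V_\chi$. By Lemma \ref{lem:topology}(1), at most one of the three meridians of a joint $P$ is resonant. In particular, $\h^0(P^\circ,V_\chi)=0$.

\smallskip
{\bf Step 1.} We find an Eulerian orientation of $\GG_0$ and a positive integer $\nu(P)$ for each edge $P$, such that:

(i) In each block of type T or S, the arc joining the two incoming ports has a nonresonant meridian.

(ii) The class of the cochain $\nu$ in $\h^1(\GG,\Z)\subset\hom(L,\Z)$ vanishes on $L_0$.

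Suppose first that $L_0$ maps to zero in $\h_1(\GG)$. This includes the case $L_0=\La$. Then (ii) holds for any $\nu$. The link components with resonant meridians, taken together, meet each joint at most once. They therefore trace closed paths in $\GG_0$ which use no edge twice. Orient these paths, and extend to an Eulerian orientation. Each resonant arc now joins an incoming port to an outgoing one, which gives (i).

Otherwise $L_0$ has rank one, and its generator maps to a nonzero 1-cycle $b$ on $\GG$. Then no meridian is resonant, so (i) is automatic. By Lemma \ref{lem:topology}(3), there is a vertex of type T or S with an edge along which $b$ flows in and an edge along which $b$ flows out. By the same lemma, we can make both edges incoming. For this orientation $b$ has both positive and negative coefficients, so some positive integral cochain $\nu$ satisfies $\nu(b)=0$.

\smallskip
{\bf Step 2.} We show that for every block $B$, with incoming ports $P$ and $P'$, the map
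\begin{equation}\label{eq:local}
\h^1(B^\circ,V_\chi)\to\h^1(P^\circ,V_\chi)\oplus\h^1(P'^\circ,V_\chi)
\end{equation}
is injective. A class in the kernel is represented by a cocycle $\xi$ which vanishes on $\pi_1(P^\circ)$ and has the form $\xi(h)=(h-1)v$ on $\pi_1(P'^\circ)$.

In types T and S, the common meridian of the two ports fixes $v$. By (i), $v=0$. Then $\xi=0$, by Lemma \ref{lem:groups} and Assumption 2.

In type C, one incoming port is an $a$-port and the other is a $b$-port. With the notation of Lemma \ref{lem:groups}(4), put $w_k=h_1\cdots h_k$. The relation $w_6=1$ gives
$$
\Big(\sum_{k=1}^6(-1)^kw_k\Big)v=0.
$$
The operator in parentheses is a Laurent polynomial, with coefficients in $\operatorname{End}_\k(V)$, in the independent elements of Assumption 1. Its exponents are the images of the $w_k$ in $L/L_0$.

The classes of the $w_k$ affinely span $\h_1(B^\circ,\Q)\cong\Q^4$. By Lemma \ref{lem:topology}(2), the convex hull of the six exponents has dimension at least $3$, and so has at least four vertices. One of these vertices comes from only one $w_k$. The coefficient at this vertex is invertible, so the determinant of the operator is nonzero. Hence $v=0$ and $\xi=0$.

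\smallskip
{\bf Step 3.} For $z\in\K^*$, consider the character $\chi_z=\chi\cdot z^\nu$. It agrees with $\chi$ on every block. By the Mayer--Vietoris sequence, $\h^1(E,V_{\chi_z})$ is the kernel of
$$
\Phi_z:\bigoplus_B\h^1(B^\circ,V_\chi)\to\bigoplus_P\h^1(P^\circ,V_\chi),
$$
$$
\Phi_z(\xi)_P=\xi_{\mathrm{head}(P)}|_P-z^{\nu(P)}\,\xi_{\mathrm{tail}(P)}|_P.
$$
The map $\Phi_z$ is polynomial in $z$, and $\Phi_0$ is the direct sum of the injective maps \eqref{eq:local}. So $\h^1(E,V_{\chi_z})=0$ for some $z\ne0$.

By (ii), $\chi_z$ belongs to the irreducible $\k$-variety of characters which agree with $\chi$ on $L_0$. By Assumption 1, $\chi$ is a generic point of this variety over $\k$. Upper semicontinuity of cohomology now gives $\h^1(E,V_\chi)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cover}}

Choose a splitting $L=\La\oplus\La'$, and write $a=a'+a''$ with $a'\in\La$ and $a''\in\La'$. Fix a basis $e_1,e_2,\ldots$ of $L$ and define $\phi_p:L\to\Z$ by $\phi_p(e_i)=\lfloor\log p\rfloor^i$. For each fixed $a\ne0$ and all large $p$, we have $0<|\phi_p(a)|<p$. Consequently, for fixed $c_0,\ldots,c_s\in L$ and all large $p$,
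\begin{equation}\label{eq:digits}
\sum_{i=0}^sp^i\phi_p(c_i)\equiv0\pmod{p^{s+1}}\quad\Longrightarrow\quad c_0=\cdots=c_s=0.
\end{equation}
Put
$$
\psi_p:L\to\Z_{p^3},\qquad\psi_p(a)=\phi_p(a'')+p\,\phi_p(a').
$$
By Lemma \ref{lem:topology}(1), for large $p$ the ordinary meridians have images of order $p^3$, and the special meridians have images of order $p^2$. So $\psi_p$ defines an epimorphism $\pi_1(O_p)\to\Z_{p^3}$ which is injective on all local groups. The corresponding covering $M_p$ is a closed hyperbolic manifold.

Let $\zeta_p=\exp(2\pi i/p^3)$ and $\g_\C=\g\otimes\C$. The space $\h^1(M_p,\g_\C)$ is the direct sum of the spaces $\h^1(O_p,\g_\C\otimes\zeta_p^{j\psi_p})$, $j\in\Z_{p^3}$. Each of these injects into the corresponding cohomology group of $E$. By Lemma \ref{lem:finite}, it is enough to prove that for large $p$,
\begin{equation}\label{eq:goal}
\h^1(E,\g_\C\otimes\zeta_p^{j\psi_p})=0\quad\text{for all }j\not\equiv0\pmod{p^3}.
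\end{equation}

Suppose that \eqref{eq:goal} fails for infinitely many $p$, with $j=j_p$. We may assume that the $p$-adic valuation $v\in\{0,1,2\}$ of $j_p$ does not depend on $p$. Choose a nonprincipal ultrafilter on this set of primes, and let $\K$ be the corresponding ultraproduct of copies of $\C$. It is an algebraically closed field. A polynomial relation with rational coefficients holds among elements of $\K$ if and only if it holds among their components for almost all $p$.

Our data define elements $t=(\zeta_p)$ and $t'=(\zeta_p^{\,p})$ of $\K$, and a character
$$
\chi=(\zeta_p^{j_p\psi_p}):L\to\K^*.
$$
The holonomies $\rho_p$ of the orbifolds $O_p$ define a representation $\rho:\pi_1(E)\to O(3,1;\K)$. Since cohomology is computed by ranks of matrices of fixed size,
\begin{equation}\label{eq:nonzero}
\h^1(E,sl(4,\K)_{Ad\rho}\otimes\chi)\ne0.
\end{equation}
Let $\k$ be the algebraic closure of $\Q(t,t')$ in $\K$. We verify the hypotheses of Proposition \ref{prop:vanish}.

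\smallskip
{\bf The representation is defined over $\k$.} Consider the $\k$-scheme of representations $\pi_1(E)\to O(3,1)$ which send each meridian to the semisimple conjugacy class with eigenvalues $1,1,t^{\pm1}$, or $1,1,t'^{\pm1}$ if the meridian is special. It contains $\rho$ as a $\K$-point. Its tangent space at $\rho$ consists of the cocycles which restrict to coboundaries on all meridians. For $\rho_p$, such cocycles descend to $\pi_1(O_p)$, and so are coboundaries by Weil rigidity. The same then holds for $\rho$. Thus the orbit of $\rho$ is open, and contains a $\k$-point. After conjugation we may assume that $\rho$ is defined over $\k$. Put $V=sl(4,\k)_{Ad\rho}$.

\smallskip
{\bf Assumption 2.} By Lemma \ref{lem:groups}(2), the only eigenvalue of $Ad\rho_p(g)$ of modulus one is $1$. Our characters take values in roots of unity of odd order. So $1+g$ is invertible for every odd $p$, and hence over $\K$.

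\smallskip
{\bf Assumption 1.} Let $L_0$ consist of those $a\in L$ for which some positive power of $\chi(a)$ lies in the group generated by $t$ and $t'$. It is a direct summand of $L$, and $\chi(L_0)\subset\k^*$. The elements $t$, $t'$ and the values of $\chi$ on a basis of a complement $L_1$ are multiplicatively independent. We claim that they are algebraically independent over $\Q$.

Otherwise, for almost all $p$, we would get a nontrivial rational linear relation among a fixed number of distinct $p^3$-th roots of unity. Such a relation is a nonzero polynomial of degree less than $p^3$ which is divisible by the cyclotomic polynomial $\sum_{i=0}^{p-1}z^{ip^2}$. The quotient has degree less than $p^2$, so the relation has at least $p$ terms. This is impossible for large $p$.

\smallskip
{\bf The subgroup $L_0$.} Each nonzero element of $L_0$ has a nonzero multiple $a$ such that, for some fixed integers $\gamma,\gamma'$ and almost all $p$,
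\begin{equation}\label{eq:relation}
j_p\,\psi_p(a)\equiv\gamma+p\gamma'\pmod{p^3}.
\end{equation}

Suppose that $v=2$. Then $p^2$ divides $\gamma+p\gamma'$, so $\gamma=\gamma'=0$. Hence $p$ divides $\psi_p(a)$, and $a''=0$ by \eqref{eq:digits}. Conversely, $\chi$ is trivial on $\La$. So $L_0=\La$.

Suppose that $v\le1$. Then $(\gamma,\gamma')\ne(0,0)$ in \eqref{eq:relation}, since $p^2$ does not divide $\psi_p(a)$. Take two such relations, with data $(a_i,\gamma_i,\gamma_i')$, $i=1,2$, and put
$$
b=\gamma_2a_1-\gamma_1a_2,\qquad d=\gamma_2'a_1-\gamma_1'a_2.
$$
If $v=0$, cross-multiplying the two relations gives $\psi_p(b)+p\,\psi_p(d)\equiv0\pmod{p^3}$. This reads
$$
\phi_p(b'')+p\,\phi_p(b'+d'')+p^2\phi_p(d')\equiv0\pmod{p^3}.
$$
By \eqref{eq:digits}, $b''=0$, $d'=0$ and $b'+d''=0$. As $b'\in\La$ and $d''\in\La'$, we get $b=d=0$. If $v=1$, then $\gamma_1=\gamma_2=0$, so $b=0$. Dividing the two relations by $p$ and cross-multiplying gives $\psi_p(d)\equiv0\pmod{p^2}$, so $d=0$ as well. In both cases $a_1$ and $a_2$ are proportional. So $\operatorname{rank}L_0\le1$.

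\smallskip
Proposition \ref{prop:vanish} now contradicts \eqref{eq:nonzero}. This proves \eqref{eq:goal} and the theorem. \qed

\section{Proof of Theorem \ref{main}}

Given $X$, choose an elementary system as in Corollary \ref{cor:system} and build the network $O_-$. Its gluing pattern does not depend on the cone orders. We may therefore choose the prime $p$ afterwards, as large as Theorem \ref{thm:cover} requires, and put $n=p^3$, $n'=p^2$. Let $M=M_p$. By Theorems \ref{thm:cover} and \ref{thm:orbifold},
$$
(\X(\pi_1(M),G),[\rho_0])=\Def(M)\cong\Def(O_-)\cong(X\times\R^k,0).
$$
This proves the theorem. \qed

\section{Corollaries of Theorem \ref{main}}

\begin{proof}[Proof of Corollary \ref{cor:murphy}]
Let $X\subset\C^N$ be defined by $g_1,\ldots,g_m$. Choose an odd integer $d$ which is at least as large as their degrees, and put
$$
f_j(\xi_0,\xi)=\xi_0^{d}\,g_j(\xi/\xi_0).
$$
These are odd homogeneous polynomials. They define a cone $\hat X$ whose open subscheme $\{\xi_0\ne0\}$ is isomorphic to $X\times\mathbb G_m$.

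Apply Theorem \ref{main} to $\hat X$. The resulting isomorphism of germs is defined on a neighborhood of the origin. For $x\in X(\R)$ and small real $\eps\ne0$, this neighborhood contains the point $((\eps,\eps x),0)$. The germ at that point is the product of $(X,x)$ with a smooth germ. The corresponding real representation $\rho$ tends to $\rho_0$ as $\eps\to0$. For small $\eps$ it is the holonomy of a convex projective structure, by the Ehresmann--Thurston principle and Koszul's openness theorem \cite{Ko}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:complex}]
We use the same manifold $M$, and compare the two real forms of $G$ as in \cite{CLT2}. Let $\theta(g)=(g^*)^{-1}$, where $g^*$ is the adjoint for the complex-bilinear Lorentzian form. The involution $\theta$ fixes $\rho_0$. The real form $PU(3,1)$ is defined by $g\mapsto\theta(\bar g)$.

Let $F:\Def(M)\to\hat X$ be the projection given by Theorem \ref{thm:orbifold}. Since $\theta$ transposes Cartan matrices, it changes the sign of every current, and $F\circ\theta=-F$. As $\hat X$ is a cone, $\sqrt{-1}\,F$ is also a smooth morphism to $\hat X$. It intertwines the real structure defined by $PU(3,1)$ with the standard real structure of $\hat X$. So the germ of the $PU(3,1)$-character scheme at $[\rho_0]$ is $(\hat X\times\R^k,0)$.

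We conclude as before, since small deformations of a faithful convex-cocompact representation to a rank one group are faithful and convex-cocompact; see e.g.\ \cite{GW}.
\end{proof}

\section{Orientable manifolds}\label{sec:orientable}

Theorem \ref{main} and Corollary \ref{cor:murphy} are false for orientable manifolds. For such a manifold, Poincar\'e duality makes the germ of the character scheme, at any stable point with trivial centralizer, the critical scheme of a function \cite{PTVV,BBJ}.

Let $X$ be the subscheme of the $(s,t)$-plane defined by the four cubic monomials, and suppose that $(X\times\C^k,0)$ were the critical scheme of a function $f$. After splitting off a nondegenerate quadratic form, $f$ would vanish to order four. The partial derivatives of its quartic part would span the space of cubics in $s,t$. That quartic would then depend only on $s$ and $t$, so its derivatives would span a space of dimension at most two. This is a contradiction.

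\begin{proof}[Proof of Theorem \ref{orientable}]
Let $X\subset\C^N$ have codimension $m$, and let $\hat X\subset\C^{N+1}$ be the cone over its projective closure. Choose homogeneous polynomials $f_1,\ldots,f_m$ over $\Q$ which vanish on $\hat X$ and have independent differentials on a dense Zariski open subset of $\hat X$. Multiplying some of them by $\xi_0$, we may assume that their degrees are odd. Near each point of $\hat X$ where the $df_j$ are independent, their zero scheme is smooth of codimension $m$, and so equals $\hat X$.

Build the network $O_+$ from $f_1,\ldots,f_m$, and let $M$ be the covering given by Theorem \ref{thm:cover}. It is orientable. By Theorem \ref{thm:orbifold}(2), a complex neighborhood $U$ of $[\rho_0]$ contains a neighborhood of the origin in $\hat X\times\C^l$ as a closed analytic subspace. Moreover, a dense subset of this subspace is open in $U$. So the germ of the subspace at each of its points is a union of irreducible components of the germ of $U$. It remains to take the points $((\eps,\eps x),0)$, as in the proof of Corollary \ref{cor:murphy}.
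\end{proof}

All our results are local. They also depend on the projective flexibility of turnovers, which are rigid in $SO(4,1)$. This leaves the following open.

\begin{question}
Does Theorem \ref{main} hold for flat conformal structures, that is, with $SO(4,1)$ in place of $G$? Can the moduli space of convex projective structures on a closed hyperbolic 3-manifold have a component with the homotopy type of any given connected finite complex?
\end{question}

\medskip
{\bf Earlier examples.} Johnson and Millson \cite{JM} used intersecting totally geodesic hypersurfaces to obtain singular deformation spaces for hyperbolic manifolds of dimension at least four. Kapovich and Millson \cite{KM1} found nonquadratic singularities for hyperbolic 3-manifold groups, at representations to $SO(3)$ and at the trivial representation.

At the holonomy of a closed hyperbolic 3-manifold, the computations of Cooper, Long and Thistlethwaite \cite{CLT1,CLT2} produced a few examples which are projectively rigid but not infinitesimally rigid, so that $\Def(M)$ is not smooth. Porti \cite{Po} described singularities caused by the ends of noncompact hyperbolic 3-orbifolds, and Garc\'ia and Porti \cite{GP} studied orbifolds with turnover ends. In the other direction, the deformation space is smooth at the hyperbolic structure for large classes of Coxeter orbifolds \cite{Ma,CL}, and is a reduced point for many Dehn fillings \cite{HP}. To our knowledge, no universality theorem was previously available for these moduli spaces.

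\end{document}
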